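\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{problem}{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\sS}{{}^{*}\mathbb{S}}
\newcommand{\sG}{{}^{*}\Gamma}
\newcommand{\sZ}{{}^{*}\mathbb{Z}}
\newcommand{\ab}{\operatorname{ab}}

\title{An Elekes--Szab\'o theorem with optimal exponent for equations over hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a torsion-free hyperbolic group, or a group discriminated by one. We prove that any system of equations of bounded degree in $k$ variables over $G$ has at most $(ND)^{k/2}(\log N)^{O(1)}$ non-degenerate solutions in a product of $k$ sets of size $N$. Here $D$ is the largest number of elements of one of the sets that satisfy a non-trivial one-variable equation of bounded degree. The bound is independent of the coefficients and of the lengths of the elements, and the exponents of $N$ and $D$ are optimal. As a consequence, every word map in $k$ variables takes at least $(N/D)^{k}/(\log N)^{O(1)}$ values on such a product. In free groups and limit groups, $D$ may be replaced by the largest intersection of one of the sets with a coset of an abelian subgroup.
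\end{abstract}

\section{Introduction}

A group $G$ is \emph{discriminated} by a group $\Gamma$ if each finite subset of $G$ is mapped injectively by some homomorphism $G\to\Gamma$. When $\Gamma$ is torsion-free hyperbolic, such groups govern the solution of equations over $\Gamma$. They include the coordinate groups of irreducible algebraic sets \cite{BMR99}, and the finitely generated ones embed into iterated extensions of centralizers of $\Gamma$ \cite{KM12}. Kharlampovich and Macdonald \cite{KMac} gave an algorithmic form of this embedding, and showed how to encode all solutions of a system by a finite diagram.

A diagram of this kind generates the solutions. It does not say how many of them can be found among elements prescribed in advance. That is the question we take up.

\begin{problem}
Given a system of equations in $k$ variables over $\Gamma$, and arbitrary subsets $A_1,\dots,A_k\subset\Gamma$ of size $N$, how many solutions can lie in $A_1\times\dots\times A_k$?
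\end{problem}

Over the complex numbers this is the problem of Elekes and Szab\'o \cite{ES12}, which grew out of the work of Elekes and R\'onyai on the number of values of a polynomial \cite{ER00}. For a hypersurface and sets in general position, the trivial bound has order $N^{k-1}$. Unless the equation comes from a commutative algebraic group, the exponent can be lowered by a positive amount \cite{ES12,BB21}. For $k=3$, the exponent $2$ can be lowered to $11/6$ \cite{RSZ16}.

For free and hyperbolic groups, the sharp results known to us concern products. Razborov \cite{Raz14} proved that $|AAA|\ge |A|^{2}/(\log|A|)^{O(1)}$ for a non-commuting finite subset of a free group, by estimating the number of solutions of $x_1x_2x_3=y_1y_2y_3$. Safin \cite{Saf11} removed the logarithm and treated all powers of $A$, and Delzant and Steenbock \cite{DS20} extended Safin's theorem to hyperbolic groups. For the equation $x_1\cdots x_k=1$, Haagerup's inequality \cite{Haa79,dlH88} gives $N^{k/2}$ times a polynomial in the \emph{lengths} of the elements. In all of these equations each variable occurs once.

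We solve the problem, up to logarithmic factors, for arbitrary equations. Throughout, $\Gamma$ is a non-trivial torsion-free hyperbolic group and $G$ is a group whose finitely generated subgroups are discriminated by $\Gamma$. Thus $G$ may be $\Gamma$ itself, a limit group over $\Gamma$, or the Lyndon completion $\Gamma^{\Z[t]}$. Call a solution \emph{non-degenerate} if the system does not become trivial when all variables but one are replaced by their values. Our main result, Theorem~\ref{Thm:Main}, bounds the number of non-degenerate solutions by
\[
(ND)^{k/2}(\log 2N)^{K}.
\]
Here $D$ bounds the number of elements of each $A_i$ that satisfy a non-trivial one-variable equation of at most twice the degree of the system. The exponent $K$ depends only on $\Gamma$, on $k$ and on that degree. So for sets in general position the exponent $k-1$ drops to $k/2$, with no exceptional equations. The theorem also bounds the degenerate solutions, and its exponents are optimal (Remark~\ref{Rem:Sharp}). To our knowledge it is new even for free groups.

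It follows that \emph{every} word map is almost as expanding as it could be: if $w$ involves $k$ variables, then $w(A_1,\dots,A_k)$ has at least $(N/D)^k/(\log 2N)^K$ elements (Corollary~\ref{Cor:WordMaps}). In a free group or a limit group, the only obstruction is a large intersection with a coset of an abelian subgroup (Corollary~\ref{Cor:Free}). We also give a version in which each $A_i$ is a set of tuples (Theorem~\ref{Thm:Tuples}). By the embedding theorem of \cite{KMac}, that version extends to finitely presented residually $\Gamma$ groups.

The first step of the proof is geometric. We show that a relation among elements that pairwise `share no information' forces one of them into a coset of a centralizer (Proposition~\ref{Prop:Straighten}). The second step removes the shared information at logarithmic cost. Information shared by two variables is counted twice in the product $|A_1|\cdots|A_k|$, and this is the source of the square root.

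Several ingredients are borrowed. Decomposing a finite set along its prefix tree and isolating periodic words are ideas from \cite{Raz14}. Dyadic decompositions into boxes are used for semilinear relations in \cite{BCSTT21}. The passage to an ultraproduct is standard in this subject \cite{BB21}, and the commutator argument in Lemma~\ref{Lem:Alternate} is the usual one for limits of actions on hyperbolic spaces \cite{Pau88}.

\subsection{Algebraic geometry over groups}

We follow the terminology of \cite{BMR99}. For a finite set $X$ of variables let $G[X]=G\ast F(X)$. An \emph{equation} is an element $w\in G[X]$, read as `$w=1$'. It is \emph{trivial} if it is the identity of $G[X]$, and \emph{constant} if it lies in $G$. Its \emph{degree} $\deg w$ is the number of occurrences of letters from $X^{\pm1}$ in its normal form. Coefficients do not contribute to the degree. A \emph{system} is any set of equations.

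\begin{definition}
Let $a=(a_1,\dots,a_k)$ be a solution of a system $S\subset G[x_1,\dots,x_k]$. A set $I\subset\{1,\dots,k\}$ is \emph{free at $a$} if every equation of $S$ becomes trivial after substituting $x_j=a_j$ for all $j\notin I$. The \emph{freedom} of $a$ is the largest size of such a set.
\end{definition}

A subset of a free set is free, so the non-degenerate solutions are exactly those of freedom $0$.

\begin{definition}
For a finite set $A\subset G$ and $r\ge1$, let $D_r(A)$ be the largest number of elements of $A$ that satisfy a single non-trivial equation in one variable of degree at most $r$. Let $\ab(A)$ be the largest number of elements of $A$ in a single coset of an abelian subgroup of $G$.
\end{definition}

Smallness of $D_r(A)$ is the analogue of the general position hypothesis of \cite{ES12}: the set $A$ has few points on any proper algebraic set of bounded degree.

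A \emph{box} is a product $B=B_1\times\dots\times B_k$ of non-empty finite sets, called its \emph{sides}. Its \emph{weight} is $\omega(B)=|B|^{1/2}$. A partition of $B$ into boxes \emph{has cost $\kappa$} if the weights of the parts add up to at most $\kappa\,\omega(B)$. Costs multiply when a partition is refined. By the Cauchy--Schwarz inequality, cutting one side into $m$ pieces has cost $\sqrt m$. Whenever $N$ bounds the sizes of the sides, we write
\[
L=\log_2(2N).
\]

\subsection{Hyperbolic groups and trees}

Fix a finite generating set of $\Gamma$, with word metric $d$, and put $|u|=d(1,u)$. The shortlex normal forms are geodesic and closed under taking prefixes. They therefore define a spanning tree of the Cayley graph, which we call the \emph{prefix tree}. Let $\Delta$ bound its valence. We write $u(t)$ for the prefix of $u$ of length $t$, and $u\wedge v$ for the longest common prefix of $u$ and $v$. We write $u\preceq v$ if $u$ is a prefix of $v$. By hyperbolicity there is an integer $\delta$ such that
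\begin{equation}\label{Eq:Thin}
d(u(t),v(t))\le\delta\qquad\text{whenever } 0\le t\le (u\cdot v)=\tfrac12\bigl(|u|+|v|-d(u,v)\bigr).
\end{equation}

The centralizer $Z(\pi)$ of an element $\pi\ne1$ of $\Gamma$ is cyclic and malnormal. In particular $\Gamma$ is a CSA group \cite{MR96}: centralizers of non-trivial elements are abelian and malnormal.

We use two standard facts about $\Lambda$-trees, where $\Lambda$ is an ordered abelian group \cite[Chapter 2]{Chi01}. First, a geodesic $0$-hyperbolic $\Lambda$-metric space with Gromov products in $\Lambda$ is a $\Lambda$-tree. Second, let $z_0,\dots,z_n$ be points of a $\Lambda$-tree with $z_{t-1}\ne z_t$ for all $t$ and $z_t\in[z_{t-1},z_{t+1}]$ for $0<t<n$. Then these points are distinct and lie in this order on a segment.

\section{Relations among separated elements}

In this section we work in an ultrapower of $\Gamma$, where bounded errors can be ignored and the Cayley graph becomes a tree. A subgroup of `constants' is fixed, and we consider a product of elements that have nothing in common beyond the constants. We straighten the corresponding path by inserting constants at its corners. The straightening can go on forever only if one of the factors lies in a coset of the centralizer of a constant.

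\subsection{The ultrapower and its tree}

Let $\bS$ be the structure whose universe is the set of hereditarily finite sets, with the membership relation. We identify $\Gamma$ with its set of normal forms, so that $\Gamma\subset\bS$, and add predicates for $\Gamma$ and its multiplication. The integers, the metric $d$ and the prefix relation are definable in $\bS$. So is each individual element, and so is a well-ordering of the universe.

Fix a non-principal ultrafilter on $\mathbb N$. Let $\sS$ be the ultrapower of $\bS$, and let $\sG$ and $\sZ$ be the ultrapowers of $\Gamma$ and $\Z$ inside it. An element of $\sZ$ is \emph{finite} if it lies in $\Z$. An \emph{internal} set or map is an ultraproduct of sets or maps. We use the following standard facts.
\begin{enumerate}
\item First-order statements transfer from $\bS$ to $\sS$, and sets and maps definable with parameters are internal. In particular $\sG$ is CSA and satisfies (\ref{Eq:Thin}).
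\item A decreasing sequence of non-empty internal sets has non-empty intersection.
\item The definable closure of any subset of $\sS$ is an elementary substructure, because there is a definable well-ordering.
\end{enumerate}
For an elementary substructure $M$ put $\Gamma_M=M\cap\sG$. This is a subgroup of $\sG$ containing $\Gamma$. Hence an element at finite distance from $\Gamma_M$ belongs to $\Gamma_M$.

Let $\Lambda=\sZ/\Z$, a divisible ordered abelian group. Let $T=\sG/\Gamma$ be the set of classes of elements of $\sG$ at finite distance from one another, and let $o\in T$ be the class of $1$. The metric $d$ induces a $\Lambda$-valued metric on $T$, and $\sG$ acts by isometries on the left.

\begin{lemma}\label{Lem:Tree}
The space $T$ is a $\Lambda$-tree. The stabilizer of $o$ is $\Gamma$, and the pointwise stabilizer of any non-degenerate segment is abelian.
\end{lemma}

\begin{proof}
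Geodesics of $\sG$ project onto geodesics of $T$. The error in the four-point inequality is finite, so $T$ is $0$-hyperbolic. Gromov products lie in $\Lambda$ by divisibility. Thus $T$ is a $\Lambda$-tree, and the stabilizer of $o$ is $\Gamma$ by definition.

The action is transitive, so it remains to consider elements $\gamma,\gamma'$ fixing $o$ and a point $yo\ne o$. The four elements $\gamma$, $\gamma'$, $y^{-1}\gamma y$, $y^{-1}\gamma' y$ lie in $\Gamma$. By transfer, some $y_0\in\Gamma$ conjugates $\gamma$ and $\gamma'$ in the same way as $y$ does. Then $yy_0^{-1}$ commutes with $\gamma$ and $\gamma'$, and it is non-trivial because $y\notin\Gamma$. Its centralizer is abelian, so $\gamma$ and $\gamma'$ commute.
\end{proof}

\subsection{Separation}

For the rest of this section fix an elementary substructure $C$ of $\sS$.

\begin{definition}
Two elementary substructures $M,M'\supset C$ are \emph{separated by $C$} if, for all $u\in\Gamma_M$ and $v\in\Gamma_{M'}$, the path from $u$ to $v$ in the prefix tree of $\sG$ contains an element of $\Gamma_C$.
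\end{definition}

Two normal forms may diverge in the prefix tree and then stay close for a long time in the Cayley graph. Nevertheless, separation passes to the tree $T$.

\begin{lemma}\label{Lem:Separate}
If $M$ and $M'$ are separated by $C$, then for all $u\in\Gamma_M$ and $v\in\Gamma_{M'}$ the segment $[uo,vo]$ of $T$ contains a point of $\Gamma_Co$.
\end{lemma}

\begin{proof}
Let $m=\lfloor(u\cdot v)\rfloor$. The median of $o,uo,vo$ is the point $u(m)o=v(m)o$. Put
\[
W=\bigl\{y\in\sG \;\bigm|\; |y|\le|u| \text{ and } d(y(t),u(t))\le\delta \text{ for all } t\le|y|\bigr\}.
\]
This set is definable from $u$ and closed under prefixes, and it contains $v(m)$ by (\ref{Eq:Thin}). The number of its elements of any one length is at most the size $b$ of the ball of radius $\delta$ in $\Gamma$. If $|c|\ge m$ and either $c\in W$ or $c\preceq v$, then $co\in[uo,vo]$. It suffices to find such an element $c$ in $\Gamma_C$.

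We construct numbers $0=t_0<t_1<\dots\le m$ with $v(t_r)\in\Gamma_C$. Given $t_r$, let $y_r$ be a longest element of $W$ having $v(t_r)$ as a prefix, chosen first in the definable well-ordering. It is definable from $u$ and $v(t_r)$, so $y_r\in\Gamma_M$. Since $v(m)$ is one of the candidates, $|y_r|\ge m$.

By separation there is $c\in\Gamma_C$ such that $y_r\wedge v\preceq c$ and such that $c\preceq y_r$ or $c\preceq v$. If $|c|\ge m$ we are done. Otherwise put $t_{r+1}=|c|+1$, so that $t_r<t_{r+1}\le m$. Both $c$ and $v(|c|)$ lie in $W$, so $d(c,v(t_{r+1}))\le2\delta+1$. Hence $v(t_{r+1})\in\Gamma_C$ and the construction continues.

Since $|y_r\wedge v|<t_{r+1}$, the element $v(t_{r+1})$ is not a prefix of $y_r$. It is a prefix of $y_{r'}$ for every $r'>r$. Therefore $y_0(m),y_1(m),\dots$ are distinct elements of $W$ of length $m$, and the construction stops after at most $b$ steps.
\end{proof}

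\subsection{Confined elements}

\begin{definition}
An element $g\in\sG$ is \emph{confined} if $g\in Z(\pi)h$ for some $\pi,h\in\Gamma_C$ with $\pi\ne1$, where $Z(\pi)$ is the centralizer in $\sG$.
\end{definition}

Elements of $\Gamma_C$ are confined, and the inverse of a confined element is confined.

\begin{lemma}\label{Lem:Alternate}
Let $g\in\sG$. Suppose that $a_0,b_0,a_1,b_1,a_2$ are distinct points lying in this order on a segment of $T$, with $a_0,a_1,a_2\in\Gamma_Co$ and $b_0,b_1\in g\Gamma_Co$. Then $g$ is confined.
\end{lemma}

\begin{proof}
Write $a_j=\alpha_jo$ and $b_j=g\beta_jo$ with $\alpha_j,\beta_j\in\Gamma_C$. The numbers $\ell=d(\beta_0,\beta_1)$ and $\lambda=\lfloor\ell/20\rfloor$ are infinite and belong to $C$. Since $a_1\in[b_0,b_1]$, the numbers $d(\alpha_0,g\beta_0)$ and $d(\alpha_0,\alpha_1)$ differ by at most $\ell$ plus a finite number. So there is a finite integer $j$ for which $\xi=d(\alpha_0,\alpha_1)+j\lambda$ satisfies $\xi\le d(\alpha_0,g\beta_0)\le\xi+\lambda$. Note that $\xi\in C$.

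For a finite integer $e$, let $Q$ be the set of all $h\in\sG$ such that
\begin{gather*}
\xi\le d(\alpha_0,h\beta_0)\le\xi+\lambda,\\
d(\alpha_0,h\beta_0)+\ell+d(h\beta_1,\alpha_2)\le d(\alpha_0,\alpha_2)+e.
\end{gather*}
Choose $e$ so that $g\in Q$. The set $Q$ is definable over $C$. If $Q=\{g\}$, then $g\in\Gamma_C$ and we are done. Otherwise, since $C$ is elementary, $Q$ contains distinct elements $h,h'\in\Gamma_C$. Put $s=gh^{-1}$ and $\pi=h'h^{-1}\ne1$. We show that $s$ and $\pi$ commute, which gives $g\in Z(\pi)h$.

Identify $[a_0,a_2]$ with an interval of $\Lambda$, and use the same letters for $\ell,\lambda$ and their images in $\Lambda$. By the second condition, each element of $Q$ maps $[\beta_0o,\beta_1o]$ into this interval, preserving the orientation. By the first, the positions of these images differ by at most $\lambda$. Hence $s$ and $\pi$ act on the segment $I=h[\beta_0o,\beta_1o]$ as translations by at most $\lambda$.

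Remove a piece of length $7\lambda$ from each end of $I$. As $\ell\ge20\lambda$, what remains is a non-degenerate segment $I'$. Every word of length at most $6$ in $s^{\pm1},\pi^{\pm1}$ acts on $I'$ as translation by the sum of the corresponding amounts. In particular
\[
z=s\pi s^{-1}\pi^{-1},\qquad szs^{-1},\qquad \pi z\pi^{-1}
\]
fix $I'$ pointwise, so they commute by Lemma~\ref{Lem:Tree}. If $z\ne1$, malnormality puts both $s$ and $\pi$ in the abelian group $Z(z)$, and then $z=1$ after all. Thus $s$ and $\pi$ commute.
\end{proof}

\subsection{Straightening a product}

\begin{proposition}\label{Prop:Straighten}
Let $M_1,\dots,M_k\supset C$ be elementary substructures that are pairwise separated by $C$. Let $n\ge1$, let $i_1,\dots,i_n$ be indices with $i_t\ne i_{t+1}$, and let $g_t\in\Gamma_{M_{i_t}}$. If $g_1\cdots g_n=1$, then some $g_t$ is confined.
\end{proposition}

\begin{proof}
Suppose that no $g_t$ is confined. Put $y_t=g_1\cdots g_t$ and $Y_t=y_t\Gamma_Co$ for $0\le t\le n$. These subsets of $T$ have three properties.
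\begin{enumerate}
\item[(i)] $Y_{t-1}\cap Y_t=\emptyset$. Otherwise $g_t\in\Gamma_C$, because the stabilizer of $o$ lies in $\Gamma_C$.
\item[(ii)] If $z\in Y_{t-1}$ and $z'\in Y_{t+1}$, then $[z,z']$ meets $Y_t$. Indeed, $y_t^{-1}z\in g_t^{-1}\Gamma_Co$ and $y_t^{-1}z'\in g_{t+1}\Gamma_Co$, so Lemma~\ref{Lem:Separate} applies.
\item[(iii)] No five consecutive points chosen along a segment belong alternately to $Y_{t-1}$ and $Y_t$. This is Lemma~\ref{Lem:Alternate}, applied to $g_t$ and to $g_t^{-1}$.
\end{enumerate}

A \emph{chain of length $j$} is a sequence $z_0,\dots,z_j$ with $z_t\in Y_t$, $z_0=o$ and $z_j=y_jo$. Its consecutive points are distinct by (i). An index $0<t<j$ is \emph{bent} if $z_t\notin[z_{t-1},z_{t+1}]$. We prove by induction on $j\le n$ that there is a chain of length $j$ without bent indices. For $j=n$ this gives $y_no\ne o$, contradicting $y_n=1$.

The case $j=1$ is clear. For the inductive step, append the new endpoint to a chain without bent indices. The resulting chain has at most one bent index. As long as there is a bent index $t$, perform the following \emph{move at $t$}: using (ii), replace $z_t$ by a point $z_t'\in Y_t\cap[z_{t-1},z_{t+1}]$.

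After the move, $t$ is not bent. To see what happens to its neighbours, let $\mu$ be the median of $z_{t-1},z_t,z_{t+1}$ before the move. If $\mu\ne z_{t-1}$, then the segments $[z_{t-1},z_t]$ and $[z_{t-1},z_t']$ leave $z_{t-1}$ in the same direction, so $t-1$ does not become bent. In the same way, $t+1$ can become bent only if $\mu=z_{t+1}$. Since $z_{t-1}\ne z_{t+1}$ by (i) and (ii), there is again at most one bent index, and it is adjacent to $t$.

Suppose the moves never stop. The bent index then performs an infinite nearest-neighbour walk on a finite interval of integers. When it passes from $t$ to a neighbour $t'$, we have $\mu=z_{t'}$. Writing $t''$ for the other neighbour, the points $z_t,z_{t'},z_t',z_{t''}$ then lie in this order on a segment. We record two consequences:
\begin{equation}\label{Eq:Move}
z_{t'}\in[z_t,z_t'],\qquad z_t'\in[z_t,z_{t''}].
\end{equation}

Some edge of the interval is crossed three times. Consider three successive crossings, from $t$ to $t'$, back to $t$, and again to $t'$.

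At the first crossing, let $a_0$ and $a_1$ be the old and new values of $z_t$, and let $b_0=z_{t'}$. By (\ref{Eq:Move}) we have $b_0\in[a_0,a_1]$.

Until the walk returns to $t$, the point $z_t=a_1$ is unchanged. Every move at $t'$ before the second crossing sends the walk away from $t$. By the second part of (\ref{Eq:Move}), such a move slides $z_{t'}$ towards $a_1$ along the segment joining them. So just before the second crossing, $z_{t'}$ is a point $b_0'\in[b_0,a_1]$ different from $a_1$. The second crossing replaces it by a point $b_1$ with $a_1\in[b_0',b_1]$. Hence $a_1\in[b_0,b_1]$.

The same argument, with $t$ and $t'$ exchanged, shows that the third crossing replaces $z_t$ by a point $a_2$ with $b_1\in[a_1,a_2]$. Therefore $a_0,b_0,a_1,b_1,a_2$ lie in this order on a segment. They belong alternately to $Y_t$ and $Y_{t'}$, contradicting (iii). So the moves stop, and the induction is complete.
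\end{proof}

\section{Counting solutions}

We now return to finite sets. We first show that separation can be arranged, one pair of maps at a time, by partitions of logarithmic cost. A compactness argument then turns Proposition~\ref{Prop:Straighten} into a statement about boxes. The counting theorems follow from that statement by induction.

\subsection{Partitioning a box}

\begin{lemma}\label{Lem:Centroid}
Let $B$ be a box with sides of size at most $N$, let $i\ne j$, and let $f\colon B_i\to\Gamma$ and $f'\colon B_j\to\Gamma$ be any maps. Then $B$ has a partition of cost $(\Delta+1)L$ into boxes $B'$ with the following property: a single element $c\in\Gamma$ lies on the path from $f(p_i)$ to $f'(p_j)$ in the prefix tree for every $p\in B'$.
\end{lemma}

\begin{proof}
Only the sides $U=B_i$ and $V=B_j$ will be cut, so we ignore the others. We obtain the cost $(\Delta+1)\log_2m$ by induction on $m=|U|+|V|$.

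Choose a centroid, that is, a vertex $c$ such that each component of the complement of $c$ in the prefix tree receives at most $m/2$ elements of $U\sqcup V$ under $f$ and $f'$. Cut $U$ into at most $\Delta+1$ parts $U_\alpha$, according to whether the image is $c$ or lies in a given component. Cut $V$ into parts $V_\alpha$ in the same way. This partition has cost $\Delta+1$.

The vertex $c$ serves for all the boxes $U_\alpha\times V_\beta$, except when $\alpha=\beta$ is a component. For these exceptional boxes, $|U_\alpha|+|V_\alpha|\le m/2$, and by the Cauchy--Schwarz inequality
\[
\sum_\alpha\bigl(|U_\alpha||V_\alpha|\bigr)^{1/2}\le\bigl(|U||V|\bigr)^{1/2}.
\]
Applying the induction hypothesis to them gives the total cost $(\Delta+1)+(\Delta+1)\log_2(m/2)$.
\end{proof}

\begin{proposition}\label{Prop:Partition}
For each $n\ge1$ there is a number $K_n$, depending only on $\Gamma$ and $n$, with the following property. Let $P=P_1\times\dots\times P_k$ be a box with sides of size at most $N$. Let $i_1,\dots,i_n$ be indices with $i_t\ne i_{t+1}$, and let $g_t\colon P_{i_t}\to G$ be arbitrary maps. Then $P$ has a partition of cost $L^{K_n}$ into boxes $B$, each of which satisfies one of the following:
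\begin{enumerate}
\item[(i)] $g_1(p_{i_1})\cdots g_n(p_{i_n})\ne1$ for all $p\in B$;
\item[(ii)] for some $t$, the set $g_t(B_{i_t})$ lies in a coset of an abelian subgroup.
\end{enumerate}
\end{proposition}

\begin{proof}
We first reduce to $G=\Gamma$. Choose a homomorphism $\phi$ to $\Gamma$ from the subgroup generated by the values of the maps $g_t$, such that $\phi$ kills no non-trivial commutator of two elements of the form $g_t(a)g_t(b)^{-1}$. If a box satisfies (i) or (ii) for the maps $\phi\circ g_t$, then it satisfies the same condition for the maps $g_t$. So assume $G=\Gamma$.

Call a box \emph{settled} if it satisfies (i) or (ii). One-point boxes are settled. Let $\rho(B)$ be the least cost of a partition of $B$ into settled boxes. If $B$ has a partition of cost $\kappa$, then one of its parts $B'$ satisfies
\begin{equation}\label{Eq:Pigeon}
\rho(B')\ge\rho(B)/\kappa,
\end{equation}
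since otherwise optimal partitions of the parts would combine to a partition of $B$ of cost less than $\rho(B)$.

Suppose the proposition fails for $n$. Then for each $\nu\in\mathbb N$ there is an instance $P(\nu)$, $g_t(\nu)$, $N_\nu$ with $\rho(P(\nu))>L_\nu^{\nu}$. Necessarily $N_\nu\ge2$, so $L_\nu\ge2$. Sides that do not occur among the $i_t$ may be discarded, so $k\le n$. Passing to a subsequence, we may assume that $k$ and $i_1,\dots,i_n$ do not depend on $\nu$. We may also take the sides to be sets of integers. Then the sequences $P(\nu)$ and $g_t(\nu)$ define an internal box $P$ and maps $g_t$, which are elements of $\sS$.

Call an internal box $B\subset P$, given by boxes $B(\nu)$, \emph{bad} if for every finite $K$ we have $\rho(B(\nu))>L_\nu^K$ for almost all $\nu$. The box $P$ is bad. Suppose that $B$ is bad, and that each $B(\nu)$ is given a partition of cost $\kappa L_\nu$, with $\kappa$ independent of $\nu$. By (\ref{Eq:Pigeon}) we can choose one part for each $\nu$ so as to obtain a bad box.

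We construct bad boxes $P=B^0\supset B^1\supset\cdots$ and finite sets $Q_0\subset Q_1\subset\cdots$ of elements of $\sS$, starting from $Q_0=\{g_1,\dots,g_n\}$. Step $m$ performs a task of one of two types.
\begin{enumerate}
\item[(a)] Given $i$ and a set $X$ definable over $Q_m$, choose $B^{m+1}$ so that its $i$-th side is contained in $X$ or disjoint from $X$. This uses partitions of cost $\sqrt2$. Put $Q_{m+1}=Q_m$.
\item[(b)] Given $i\ne j$ and maps $f,f'\colon\sS\to\sG$ definable over $Q_m$, choose $B^{m+1}$ and $c\in\sG$ so that $c$ lies on the path from $f(p_i)$ to $f'(p_j)$ in the prefix tree for every $p\in B^{m+1}$. This uses Lemma~\ref{Lem:Centroid} for each $\nu$. Put $Q_{m+1}=Q_m\cup\{c\}$.
\end{enumerate}
There are countably many tasks over each $Q_m$, so we can arrange that every one of them is eventually performed. Let $C$ be the definable closure of $\bigcup_mQ_m$.

A bad box is not settled. So each $B^m$ contains a point at which $g_1(p_{i_1})\cdots g_n(p_{i_n})=1$. These points form a decreasing sequence of non-empty internal sets, so there is one such point $p$ in all the $B^m$.

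Let $M_i$ be the definable closure of $C\cup\{p_i\}$. Every element of $\Gamma_{M_i}$ has the form $f(p_i)$, where $f\colon\sS\to\sG$ is definable over some $Q_m$. By the tasks (b), the structures $M_1,\dots,M_k$ are pairwise separated by $C$. Proposition~\ref{Prop:Straighten} now gives an index $t$ and elements $\pi,h\in\Gamma_C$, with $\pi\ne1$, such that $g_t(p_{i_t})\in Z(\pi)h$.

The set $X=g_t^{-1}(Z(\pi)h)$ is definable over some $Q_m$ and contains $p_{i_t}$. By the tasks (a), it contains the $i_t$-th side of some $B^{m'}$. Then $B^{m'}(\nu)$ satisfies (ii) for almost all $\nu$. This contradicts the fact that $B^{m'}$ is bad.
\end{proof}

\subsection{The square-root bound}

We are ready for the main theorem.

\begin{theorem}\label{Thm:Main}
For all $k,d\ge1$ there is a number $K$, depending only on $\Gamma$, $k$ and $d$, with the following property. Let $S\subset G[x_1,\dots,x_k]$ be a system of equations of degree at most $d$. Let $A_1,\dots,A_k\subset G$ be non-empty finite sets with $|A_i|\le N$ and $D_{2d}(A_i)\le D\le N$. Then for each $s\ge0$, the number of solutions of $S$ in $A_1\times\dots\times A_k$ of freedom at most $s$ is at most
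\[
L^{K}\,(N/D)^{s/2}\,D^{k/2}\,\bigl(|A_1|\cdots|A_k|\bigr)^{1/2}.
\]
In particular, there are at most $L^K(ND)^{k/2}$ non-degenerate solutions.
\end{theorem}

\begin{proof}
Let $K_0=\max_{n\le d}K_n$. We prove the bound with $K=kK_0$ by induction on $k$, starting from the trivial case $k=0$. Write $P=A_1\times\dots\times A_k$.

If $S$ contains a non-trivial constant, there are no solutions. If all equations of $S$ are trivial, then every solution has freedom $k$. In that case we may assume $s\ge k$, and the bound follows from
\[
|P|\le N^{k/2}\omega(P)=(N/D)^{k/2}D^{k/2}\omega(P).
\]

Otherwise choose a non-constant $w\in S$. Group together consecutive occurrences of the same variable in its normal form. This gives
\[
w=g_1\cdots g_n,\qquad g_t\in G[x_{i_t}]\setminus G,\qquad i_t\ne i_{t+1},
\]
with $n\le d$ and $\deg g_t\le d$. Regard each $g_t$ as a map $A_{i_t}\to G$, and partition $P$ by Proposition~\ref{Prop:Partition}. Boxes of type (i) contain no solutions.

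Let $B$ be a box of type (ii), say $g_t(B_i)\subset H\gamma$ with $i=i_t$ and $H$ abelian. Put $u=g_t\gamma^{-1}\in G[x_i]\setminus G$. If $H=1$, then all elements of $B_i$ satisfy the non-trivial equation $u=1$. Otherwise they satisfy $u\pi u^{-1}\pi^{-1}=1$ for an element $\pi\in H\setminus\{1\}$. This equation is non-trivial, since the centralizer of $\pi$ in the free product $G[x_i]$ lies in $G$, and its degree is at most $2d$. In both cases $|B_i|\le D$, and hence $|B_i|\le(D|B_i|)^{1/2}$.

For each $a\in B_i$ substitute $x_i=a$ in $S$. This gives a system of degree at most $d$ in $k-1$ variables, and the substitution does not increase the freedom of a solution. By induction, the number of solutions in $B$ of freedom at most $s$ is at most
\[
|B_i|\cdot L^{(k-1)K_0}(N/D)^{s/2}\prod_{j\ne i}\bigl(D|B_j|\bigr)^{1/2}
\le L^{(k-1)K_0}(N/D)^{s/2}D^{k/2}\,\omega(B).
\]
The weights of the boxes add up to at most $L^{K_0}\omega(P)$, and the theorem follows.
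\end{proof}

Applying the theorem to the equation $w(x)=w(y)$ gives an analogue of the Elekes--R\'onyai theorem.

\begin{corollary}\label{Cor:WordMaps}
Let $w\in G[x_1,\dots,x_k]$ have degree at most $d$, and suppose that every variable occurs in its normal form. Let $A_1,\dots,A_k\subset G$ satisfy $|A_i|=N$ and $D_{4d}(A_i)\le D\le N$. Then
\[
|w(A_1,\dots,A_k)|\ge\frac{(N/D)^k}{L^{K}},
\]
where $K$ depends only on $\Gamma$, $k$ and $d$.
\end{corollary}

\begin{proof}
The case $N=1$ is trivial. For $N\ge2$ we have $L\ge2$, so constant factors can be absorbed into $L^K$. We may therefore assume $N\ge2kdD$. Let $P=A_1\times\dots\times A_k$.

If $u\in G[x_1,\dots,x_k]$ involves $x_i$, write
\begin{equation}\label{Eq:Normal}
u=c_0x_i^{e_1}c_1\cdots x_i^{e_m}c_m,
\end{equation}
where $m\ge1$, the $e_j$ are non-zero, the $c_j$ do not involve $x_i$, and $c_1,\dots,c_{m-1}$ are non-trivial. Substitute values for the other variables. If none of $c_1,\dots,c_{m-1}$ takes the value $1$, the result is a non-constant equation in $x_i$. When $\deg u\le d$, this equation has at most $D$ solutions in $A_i$. Since $\sum_j\deg c_j<\deg u$, induction on the degree shows that a non-trivial $u$ of degree at most $d$ has at most $(\deg u)DN^{k-1}$ solutions in $P$.

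Call $a\in P$ \emph{regular} if, for each $i$, substituting $x_j=a_j$ for all $j\ne i$ leaves $w$ non-constant. Apply the bound just proved to the coefficients $c_1,\dots,c_{m-1}$ of $w$ in (\ref{Eq:Normal}), for each $i$. It shows that at most $kdDN^{k-1}\le N^k/2$ points of $P$ are not regular.

A pair $(a,b)$ of regular points with $w(a)=w(b)$ is a non-degenerate solution of the equation $w(x)w(y)^{-1}=1$, which has $2k$ variables and degree at most $2d$. By Theorem~\ref{Thm:Main} there are at most $L^{K}(ND)^k$ such pairs. By the Cauchy--Schwarz inequality, $w$ takes at least $(N^k/2)^2/\bigl(L^K(ND)^k\bigr)$ values on the regular points.
\end{proof}

\subsection{Free groups and limit groups}

Now let $\Gamma=F$ be the free group of rank two. Then $G$ may be any free group or any limit group. In this case general position has a simple meaning. We deduce it from two known results.
\begin{enumerate}
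\item The solution set of a non-trivial one-variable equation over $F$ is a finite union of sets of the form $u\langle v\rangle u'$, where $v$ may be trivial \cite{CR00}.
\item The theory of $F$ does not have the finite cover property \cite{Skl18}. Consequently, in a definable family of sets, taken modulo a definable equivalence relation, the finite members have bounded size \cite[Theorem II.4.4]{She90}. In particular, being infinite is a first-order condition on the parameters of such a family.
\end{enumerate}

\begin{lemma}\label{Lem:OneVariable}
Let $\Gamma=F$. For each $r$ there is a number $M_r$ such that $D_r(A)\le M_r\ab(A)$ for every finite set $A\subset G$.
\end{lemma}

\begin{proof}
A non-constant one-variable equation of degree at most $r$ has the form (\ref{Eq:Normal}), with finitely many possibilities for the exponents. Fix the exponents and regard the coefficients as parameters, subject to $c_1,\dots,c_{m-1}\ne1$.

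First let $G=F$. Two distinct cosets $Z(\pi)\gamma$, with $\pi\ne1$, have at most one common point. So by the first result, only finitely many such cosets contain infinitely many solutions, and only finitely many solutions lie outside those cosets. By the second result, both of these finite sets vary in definable families, and so have bounded size. Thus every solution set is covered by at most $M_r$ cosets of abelian subgroups, for some $M_r$.

For general $G$, let $A'\subset A$ be the set of solutions in $A$. Map the subgroup generated by $A'$ and the coefficients to $F$, keeping non-trivial the elements $c_1,\dots,c_{m-1}$ and all non-trivial commutators of elements $ab^{-1}$ with $a,b\in A'$. The image of $A'$ is covered by $M_r$ cosets of abelian subgroups. The elements of $A'$ that map into one such coset lie in one coset of an abelian subgroup of $G$.
\end{proof}

\begin{corollary}\label{Cor:Free}
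For all $k,d\ge1$ there is a number $K$ with the following property. Let $G$ be a free group or a limit group, and let $A_1,\dots,A_k\subset G$ be sets of size $N$ with $\ab(A_i)\le D$.
\begin{enumerate}
\item[(i)] Any system of equations of degree at most $d$ in $k$ variables has at most $L^K(ND)^{k/2}$ non-degenerate solutions in $A_1\times\dots\times A_k$.
\item[(ii)] Any word $w$ of degree at most $d$ that involves all $k$ variables satisfies $|w(A_1,\dots,A_k)|\ge(N/D)^k/L^K$.
\end{enumerate}
\end{corollary}

\begin{proof}
The case $N=1$ is trivial. Otherwise apply Theorem~\ref{Thm:Main} and Corollary~\ref{Cor:WordMaps} with $\min(N,M_{4d}D)$ in place of $D$, and absorb the constants into $L^K$.
\end{proof}

For example, a coset of a cyclic subgroup of $F$ meets the ball $B_R$ of radius $R$ in at most $2R+1$ points. So a system of bounded degree has at most $R^{O(1)}|B_R|^{k/2}$ non-degenerate solutions in $B_R^k$, uniformly in its coefficients.

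\begin{remark}\label{Rem:Sharp}
The exponents are optimal, already in free groups. In both examples below, the value of $\ab$ is found by counting collinear points in the abelianization.

Let $S_1,\dots,S_k$ be disjoint $m$-element subsets of a free basis, where $k\ge2$ and indices are taken modulo $k$. Put $A_i=\{uv^{-1}\mid u\in S_i,\ v\in S_{i+1}\}$. Then $N=m^2$ and $\ab(A_i)\le2$. The equation $x_1\cdots x_k=1$ has at least $m^k=N^{k/2}$ solutions, all of them non-degenerate.

Next let $a,u_1,\dots,u_m$ belong to a free basis and let $D\ge2$. Put $A=\{u_ia^j\mid 1\le i\le m,\ 1\le j\le D\}$, so that $N=mD$ and $\ab(A)=D$. The equation $xax^{-1}=yay^{-1}$ has $ND$ solutions in $A^2$. Take $(k-s)/2$ copies of this equation in disjoint pairs of variables, and add $s$ unused variables. This system has $N^s(ND)^{(k-s)/2}$ solutions of freedom $s$, which is the bound of Theorem~\ref{Thm:Main} without its logarithmic factor. Finally, the word $x_1ax_1^{-1}\cdots x_kax_k^{-1}$ takes at most $(N/D)^k$ values on $A^k$.
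\end{remark}

\subsection{Sets of tuples and residually $\Gamma$ groups}

The same method applies when the variables are divided into blocks $X_1,\dots,X_k$ and each block ranges over a finite set of tuples. For a finite set $Q\subset G^{X_i}$, let $E_d(Q)$ be the maximum of $\ab(u(Q))$ over all $u\in G[X_i]$ of degree at most $d$. It counts the distinct values that a word can take on $Q$ inside one coset of an abelian subgroup.

\begin{theorem}\label{Thm:Tuples}
Let $V$ be the solution set of a system of $m$ equations of degree at most $d$ in the variables $X_1\sqcup\dots\sqcup X_k$. Let $P=P_1\times\dots\times P_k$ be a box with $P_i\subset G^{X_i}$, $|P_i|\le N$ and $E_d(P_i)\le E$. Then $V\cap P$ is a disjoint union of boxes of total weight at most
\[
L^{K}E^{md/2}\,\omega(P),
\]
where $K$ depends only on $\Gamma$, $m$ and $d$. In particular, suppose that fixing any $k-1$ blocks leaves at most $\sigma$ points of $V\cap P$. Then
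\[
|V\cap P|\le L^KE^{md/2}(\sigma N)^{k/2}.
\]
\end{theorem}

\begin{proof}
Let $K_0=\max_{n\le d}K_n$. We show that for one equation $w$ of degree $e\le d$, the box $P$ has a partition of cost $(L^{K_0}E^{1/2})^{e}$ into boxes on which $w=1$ holds either everywhere or nowhere. This is clear for $e=0$.

For $e>0$, write $w=g_1\cdots g_n$ with $n\le e$, $g_t\in G[X_{i_t}]\setminus G$ and $i_t\ne i_{t+1}$, by grouping the letters of its normal form. Apply Proposition~\ref{Prop:Partition}. Boxes of type (i) need no further treatment. On a box of type (ii), some $g_t$ takes at most $E$ values. Cut the corresponding side according to this value, at cost $E^{1/2}$. On each new box $g_t$ may be replaced by a constant. This lowers the degree, so the induction hypothesis applies.

Treating the $m$ equations in turn proves the first assertion, with $K=mdK_0$. Under the additional hypothesis, a box $B\subset V\cap P$ has sides of size at most $\sigma$. Hence $|B|=\omega(B)^2\le\sigma^{k/2}\omega(B)$, and the second assertion follows by summing over the boxes.
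\end{proof}

Finally, let $R$ be a finitely presented group that is only \emph{residually} $\Gamma$, meaning that each non-trivial element survives in some homomorphism to $\Gamma$. The main theorem of \cite{KMac} constructs an embedding
\[
\phi_1\times\dots\times\phi_r\colon R\to H_1\times\dots\times H_r,
\]
where each $H_j$ is an iterated extension of centralizers of $\Gamma$. Each $H_j$ is discriminated by $\Gamma$ \cite{KM12}.

\begin{corollary}
Theorem~\ref{Thm:Tuples} holds for equations over $R$, with $m$ replaced by $rm$, provided that $E$ bounds the numbers $E_d(\phi_j(P_i))$, computed in $H_j$, for all $i$ and $j$.
\end{corollary}

\begin{proof}
A point solves an equation over $R$ if and only if, for every $j$, its image solves the image of that equation in $H_j$. Proposition~\ref{Prop:Partition} allows arbitrary maps on the sides of a box. So the proof of Theorem~\ref{Thm:Tuples} applies to these $rm$ conditions in turn.
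\end{proof}

\begin{remark}
The exponents $K$ come from a compactness argument, and we have not computed them. We also do not know whether the square-root bound extends from algebraic sets to all first-order definable sets, under a suitable general position hypothesis.
\end{remark}

\end{document}
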